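# THE WEAK FIXED POINT PROPERTY FOR B-CONVEX SPACES AND SYMMETRIC OPERATOR SPACES

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We prove that every Banach space of non-trivial type has the weak fixed point property for nonexpansive mappings. Thus $L_1$, in which Alspach found the first counterexample, is finitely representable in every counterexample. The property also holds for every equivalent norm on a separable space whose dual has the weak\* uniform Kadec–Klee property. If a symmetric function space $E$ has order-continuous norm and does not contain $L_1[0,1]$ as a set, then all the operator spaces $E(\mathcal M)$ have the property. Up to symmetric renorming, the condition on $L_1[0,1]$ is necessary. The proofs rest on a Lipschitz parametrisation of approximate fixed points by the simplex of $\ell_1$ and on a nonlinear form of Mazur's theorem.

## 1. Introduction and preliminaries

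A Banach space has the *weak fixed point property* (wFPP) if every nonexpansive self-map of a non-empty weakly compact convex subset has a fixed point. Alspach [Al] showed that $L_1[0,1]$ fails this property. The classical positive results depend on the shape of the given unit ball, through normal structure [Ki], unconditionality [Li], uniform non-squareness [GLM] or a uniform Kadec–Klee property of the dual [DRT]. For symmetric operator spaces, Dodds, Dodds, Dowling, Lennard and Sukochev [DDDLS] obtained fixed point theorems from a uniform Kadec–Klee property for local convergence in measure. They also showed that this route requires a lower $q$-estimate.

General theorems which survive every renorming are recent. The wFPP was proved for all reflexive spaces in [O], and an extension to spaces with the Radon–Nikodým property is presented in [Ta]. Barroso [Ba] proved it for spaces isomorphic to subspaces of $c_0$. More generally, he treated spaces in which weakly null sequences have subsequences whose $N$-term sums are $o(N^\theta)$, where $\theta=(3-\sqrt5)/2$. None of these theorems covers all renormings of $c_0\oplus\ell_2$.

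Our purpose is to show that a space without the wFPP must resemble $L_1$. The principal result (Theorem 2.7) gives the wFPP whenever the Rademacher averages of $N$ successive vectors in a weakly null tree are $o(N)$, and also for a transfinite extension of this class. It applies to all spaces of non-trivial type, which need not have the Radon–Nikodým property (see [Pi], Chapter 12). It also applies to all spaces of Szlenk index at most $\omega$, so that the theorem of [DRT] for separable spaces holds for every equivalent norm.

The same method settles the question for order-continuous symmetric operator spaces, up to symmetric renorming. No lower estimate is needed, and $L_1[0,1]$ is the only obstruction (Theorem 2.10 and Corollary 2.11). In Section 3 we allow an additional strongly regular summand, and so include the theorems of [O] and [Ta].

Compositions of resolvents of increasing accuracy occur in [Ba], where they are traced to [O]. The new point is Proposition 2.1: when such a composition is damped, it depends on the damping coefficients in an $\ell_1$-Lipschitz way. This reduces the fixed point problem to a concentration problem of the kind studied by Kalton and Randrianarivony [KR].

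We now fix notation. Complex spaces are regarded as real spaces, $\mathcal U$ is a free ultrafilter on $\mathbb N$, and $r_1,r_2,\dots$ are independent random signs. A dual space has the *weak\* uniform Kadec–Klee property* if for each $\epsilon>0$ there is $\delta\in(0,1)$ with the following property: whenever $f_k\to f$ weak\* in its unit ball and $\|f\|>1-\delta$, we have $\limsup_k\|f_k-f\|\le\epsilon$.

For a set $A$, let $\Delta(A)$ be the set of finitely supported probability vectors on $A$ with rational entries, equipped with the $\ell_1$ metric. The point mass at $a$ is denoted by $\mathbf 1_a$. Put $\Delta=\Delta(\mathbb N)$. A sequence $(\nu_n)$ in $\Delta$ is *escaping* if $\nu_n$ is supported in $[n,\infty)$ for each $n$. A map from $\Delta$ into a Banach space is *admissible* if it is Lipschitz and has relatively weakly compact range.

Let $F$ be a nonexpansive self-map of a weakly compact convex set $K$ of diameter $1$. An *approximate fixed point sequence* is a sequence $(z_n)$ in $K$ with $\|Fz_n-z_n\|\to0$. Put $\lambda_n=2^{-n^2}$. By the contraction principle, the equation
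$$R_na=\lambda_na+(1-\lambda_n)F(R_na)$$
defines a nonexpansive map $R_n:K\to K$, and
$$\|FR_na-R_na\|\le\lambda_n,\qquad \|R_na-a\|\le\lambda_n^{-1}\|Fa-a\|.\tag{1.1}$$
The second estimate follows from $\|R_na-a\|\le(1-\lambda_n)(\|R_na-a\|+\|Fa-a\|)$.

We use the following standard facts, the last of which is the Goebel–Karlovitz lemma. See [GK].

**Proposition 1.1.** *If $X$ fails the wFPP, then there are a separable weakly compact convex set $K\subseteq X$ of diameter $1$ and a nonexpansive map $F:K\to K$ which leaves no proper non-empty closed convex subset invariant. For every approximate fixed point sequence $(z_n)$ and every $a\in K$,*
$$\|z_n-a\|\to1.\tag{1.2}$$

## 2. The weak fixed point property

The following proposition holds in every Banach space.

**Proposition 2.1.** *Let $F$ be a nonexpansive self-map of a weakly compact convex set $K$ of diameter $1$, and let $0<\epsilon<1$. There is a Lipschitz map $\Phi:\Delta\to K$ such that, for every escaping sequence $(\nu_n)$, some approximate fixed point sequence $(z_n)$ satisfies*
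$$\limsup_n\|\Phi(\nu_n)-z_n\|\le\epsilon.$$

**Proof.** Fix $x_0\in K$. For $\nu\in\Delta$ put
$$s_i=\epsilon^{\nu(i)},\qquad G_i(a)=R_i\big((1-s_i)x_0+s_ia\big),\qquad \Phi^L(\nu)=G_1G_2\cdots G_L(x_0).$$
Each $G_i$ is $s_i$-Lipschitz, and replacing $s_i$ by $s_i'$ moves its values by at most $|s_i-s_i'|$. Changing one factor at a time, we obtain
$$\|\Phi^L(\nu)-\Phi^L(\nu')\|\le\log(1/\epsilon)\,\|\nu-\nu'\|_1.$$
Let $\Phi(\nu)$ be the weak limit of $\Phi^L(\nu)$ along $\mathcal U$. Then $\Phi$ satisfies the same inequality.

Suppose that $\nu$ is supported in $[n,L]$. The map $G_1\cdots G_L$ has Lipschitz constant at most $\prod_i s_i=\epsilon$. Hence $\|\Phi^{L'}(\nu)-\Phi^L(\nu)\|\le\epsilon$ for all $L'\ge L$, and so $\|\Phi(\nu)-\Phi^L(\nu)\|\le\epsilon$.

Put $z=G_n\cdots G_L(x_0)$. This point lies in $R_n(K)$, so $\|Fz-z\|\le\lambda_n$. Since $G_i=R_i$ for $i<n$, (1.1) gives
$$\|\Phi^L(\nu)-z\|=\|R_1\cdots R_{n-1}z-z\|\le\sum_{i<n}\|R_iz-z\|\le\sum_{i<n}\frac{\lambda_n}{\lambda_i}\le4^{1-n}.$$
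Applying this to $\nu=\nu_n$ proves the proposition. ∎

For the set of Proposition 1.1, it follows that $\Phi$ converges in norm along no escaping sequence. An *affine* admissible map always converges along some escaping sequence, by Mazur's theorem. We seek conditions under which this remains true without affinity.

Let $\mathcal Q$ be a countable, possibly empty, family of continuous seminorms on $X$. We say that $x_k\to x$ *in $\mathcal Q$* if $x_k\to x$ weakly and $q(x_k-x)\to0$ for all $q\in\mathcal Q$. A *$\mathcal Q$-null tree of height $N$* is a family of vectors $x(k_1,\dots,k_j)$ in the unit ball, where $1\le j\le N$ and $k_i\in\mathbb N$, which tend to $0$ in $\mathcal Q$ as the last index tends to infinity. For a continuous seminorm $p$ put
$$b_N(p,\mathcal Q)=\sup\ \limsup_{k_1}\cdots\limsup_{k_N}\ \mathbb E\,p\Big(\sum_{j=1}^Nr_j\,x(k_1,\dots,k_j)\Big),$$
where the supremum is over all such trees.

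**Definition 2.2.**

*(i) The seminorm $p$ is asymptotically B-convex over $\mathcal Q$ if $b_N(p,\mathcal Q)/N\to0$.*

*(ii) The family $\mathcal Q$ has the Mazur property if, for every countable family of admissible maps into $X$, there is one escaping sequence along which they all converge in $\mathcal Q$.*

*(iii) The seminorm $p$ has the approximate Mazur property if, for every $\eta>0$ and every countable family $\mathcal F$ of $1$-Lipschitz admissible maps into $X$, there is an escaping sequence $(\nu_n)$ such that, for each $\Phi\in\mathcal F$, the sequence $\Phi(\nu_n)$ has a weak limit $c_\Phi$ and $\limsup_np(\Phi(\nu_n)-c_\Phi)\le\eta$.*

Part (i) is a sequential, relative variant of the notion studied in [BF]. The empty family has the Mazur property, by the Eberlein–Šmulian theorem and a diagonal argument.

In the next proof, the decomposition by iterated weak limits follows [KR]. The use of biased coins is in the spirit of [IVV].

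**Lemma 2.3.** *If $\mathcal Q$ has the Mazur property and $p$ is asymptotically B-convex over $\mathcal Q$, then $p$ has the approximate Mazur property.*

**Proof.** We may assume that $p\le\|\cdot\|$. Let $\mathcal F$ be as in Definition 2.2(iii). Fix $0<\rho<1$ and choose $N$ with $b_N(p,\mathcal Q)<\rho^2N$. For $\Phi\in\mathcal F$ define
$$\Phi_N(\sigma_1,\dots,\sigma_N)=\Phi\Big(\frac{\sigma_1+\dots+\sigma_N}N\Big),\qquad\sigma_i\in\Delta.$$
For $j=N,N-1,\dots,1$ in turn, apply the Mazur property to the countably many maps $\Phi_j(\sigma_1,\dots,\sigma_{j-1},\cdot)$. This gives an escaping sequence $(\nu_{j,k})_k$ for which all the limits
$$\Phi_{j-1}(\sigma_1,\dots,\sigma_{j-1})=\lim_k\Phi_j(\sigma_1,\dots,\sigma_{j-1},\nu_{j,k})$$
exist in $\mathcal Q$. Each $\Phi_j$ is $1/N$-Lipschitz in each variable and takes values in the weak closure of $\Phi(\Delta)$, so the recursion can continue. It ends with a vector $\Phi_0$.

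Fix $\Phi\in\mathcal F$. For $k=(k_1,\dots,k_N)$ put
$$D_j(k_1,\dots,k_j)=\Phi_j(\nu_{1,k_1},\dots,\nu_{j,k_j})-\Phi_{j-1}(\nu_{1,k_1},\dots,\nu_{j-1,k_{j-1}}),$$
$$u(k)=\sum_{j=1}^ND_j=\Phi\Big(\frac1N\sum_{j=1}^N\nu_{j,k_j}\Big)-\Phi_0.$$
Since $\Delta$ has diameter $2$, the vectors $\frac N2D_j$ form a $\mathcal Q$-null tree, and changing one coordinate of $k$ moves $u(k)$ by at most $2/N$. Let $\mathcal U_N$ be the ultrafilter on $\mathbb N^N$ corresponding to the iterated limit $\lim_{k_1,\mathcal U}\cdots\lim_{k_N,\mathcal U}$. We claim that
$$\lim_{k,\,\mathcal U_N}p(u(k))\le5\rho.\tag{2.1}$$
If this fails, then $\mathcal U_N$ contains the set $G$ of all $k$ satisfying
$$p(u(k))>5\rho\quad\text{and}\quad\mathbb E\,p\Big(\sum_jr_jD_j\Big)<2\rho^2.$$

We choose finitely supported probabilities $\pi_1,\dots,\pi_N$ on $\mathbb N$, with product supported in $G$, such that
$$\Big\|\int D_j(k_1,\dots,k_{j-1},l)\,d\pi_j(l)\Big\|\le\frac\rho N\qquad(k_i\in\operatorname{supp}\pi_i,\ i<j).\tag{2.2}$$
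To do this, call a string of length $j<N$ *good* if the set of its continuations into $G$ belongs to $\mathcal U_{N-j}$. A string of length $N$ is good if it lies in $G$. The empty string is good. Suppose that all strings in the finite support of $\pi_1\times\dots\times\pi_{j-1}$ are good. The integers $l$ which extend all of them to good strings form a member of $\mathcal U$, hence an infinite set. Mazur's theorem, applied in a finite power of $X$, gives a probability $\pi_j$ on this set which satisfies (2.2).

Now let $k$ be random with law $\pi_1\times\dots\times\pi_N$. Let $\delta_1,\dots,\delta_N$ be $\{0,1\}$-valued variables of mean $\rho$, independent of each other and of $k$. Put $\xi_j=1-\delta_j/\rho$, so that
$$u=\sum_j\xi_jD_j+\rho^{-1}\sum_j\delta_jD_j.$$
Let $\mathcal G$ be the $\sigma$-algebra generated by all the variables $\delta_j$ and $(1-\delta_j)k_j$. Conditional expectation on $\mathcal G$ integrates out precisely those $k_j$ for which $\delta_j=1$. Therefore
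$$\|u-\mathbb E(u\mid\mathcal G)\|\le\frac2N\sum_j\delta_j,\qquad\|\mathbb E(\delta_jD_j\mid\mathcal G)\|\le\frac{\rho\,\delta_j}N,$$
where the second estimate uses (2.2). It follows that
$$\mathbb E\,p(u)\le3\rho+\mathbb E\,p\Big(\sum_j\xi_jD_j\Big).$$
The $\xi_j$ have mean zero. If $(\xi_j')$ is an independent copy, the variables $\xi_j-\xi_j'$ are independent, symmetric and bounded by $1/\rho$. For fixed $k\in G$, Jensen's inequality and the contraction principle give
$$\mathbb E\,p\Big(\sum_j\xi_jD_j\Big)\le\mathbb E\,p\Big(\sum_j(\xi_j-\xi_j')D_j\Big)\le\frac1\rho\,\mathbb E\,p\Big(\sum_jr_jD_j\Big)<2\rho.$$
Thus $\mathbb E\,p(u)\le5\rho$, contrary to the definition of $G$. This proves (2.1).

Enumerate $\mathcal F$. By (2.1), for each $n$ there is $k$ with all $k_j\ge n$ such that $p(u(k))<6\rho$ for the first $n$ members of $\mathcal F$. The corresponding vectors $\nu_n=N^{-1}\sum_j\nu_{j,k_j}$ form an escaping sequence. Pass to a subsequence along which every $\Phi\in\mathcal F$ has a weak limit $c_\Phi$. Then $p(c_\Phi-\Phi_0)\le6\rho$, so Definition 2.2(iii) holds with $\eta=12\rho$. ∎

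The limits $c_\Phi$ depend on $\eta$, so a diagonal argument does not give exact convergence. To obtain it, we adjoin such limits to the simplex as new vertices, $\omega_1$ times, and use separability.

**Lemma 2.4.** *If each of the continuous seminorms $p_1\le p_2\le\cdots$ has the approximate Mazur property, then $\{p_1,p_2,\dots\}$ has the Mazur property.*

**Proof.** Let $\Phi_1,\Phi_2,\dots$ be admissible maps, which we may assume to be $1$-Lipschitz. The weak closure $W_j$ of $\Phi_j(\Delta)$ is weakly compact and norm separable. Order $A=\omega_1\times\mathbb N$ lexicographically, and identify $\mathbb N$ with $\{0\}\times\mathbb N$. We extend each $\Phi_j$ to a $1$-Lipschitz map $\Delta(A)\to W_j$ by transfinite recursion.

Let $a=(\alpha,m)$ with $\alpha\ge1$. Suppose that the extensions are defined on the countable set $\Delta(A_a)$, where $A_a=\{b\in A:b<a\}$. Choose ordinals $\alpha_1\le\alpha_2\le\dots<\alpha$ with $\sup_n(\alpha_n+1)=\alpha$. Let $\iota:\Delta\to\Delta(A_a)$ be induced by $n\mapsto(\alpha_n,n)$. The countably many maps
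$$\nu\mapsto t^{-1}\Phi_j\big((1-t)\sigma+t\,\iota\nu\big),\qquad j\in\mathbb N,\quad\sigma\in\Delta(A_a),\quad t\in\mathbb Q\cap(0,1],$$
are admissible and $1$-Lipschitz. Apply the approximate Mazur property of $p_m$ to them, with $\eta=2^{-m-1}$. Let $(\sigma^a_k)_k$ be the image under $\iota$ of the resulting escaping sequence, and define
$$\Phi_j\big((1-t)\sigma+t\mathbf 1_a\big)=\text{weak-}\lim_k\Phi_j\big((1-t)\sigma+t\sigma_k^a\big).$$
Substituting $\sigma_k^a$ for $\mathbf 1_a$ does not increase $\ell_1$ distances, so the extension is $1$-Lipschitz. Moreover, for fixed $j,\sigma,t$ and all large $k$,
$$p_m\Big(\Phi_j\big((1-t)\sigma+t\mathbf 1_a\big)-\Phi_j\big((1-t)\sigma+t\sigma^a_k\big)\Big)\le t\,2^{-m}.\tag{2.3}$$
This completes the recursion.

Put
$$d_m(\sigma,\sigma')=\max_{j\le m}p_m\big(\Phi_j(\sigma)-\Phi_j(\sigma')\big),\qquad\Delta_{\beta,m}=\Delta\big([\beta,\omega_1)\times[m,\infty)\big).$$
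We claim the following.

$(*)$ *For each $\sigma\in\Delta_{\beta+1,m}$ there is $\sigma'$, supported in $\{\beta\}\times[m+1,\infty)$, with $d_m(\sigma,\sigma')\le2^{1-m}$.*

Let $c(\sigma)=\sum_{\alpha,n}2^{-n}\sigma(\alpha,n)$, which is initially at most $2^{-m}$. Let $a=(\alpha,l)$ be the largest point of the support, and let $t$ be its mass. If $\alpha>\beta$, replace $t\mathbf 1_a$ by $t\sigma_k^a$. Here $k$ is taken so large that $\sigma_k^a\in\Delta_{\beta,l+1}$ and that (2.3), with $l$ in place of $m$, holds for $j\le m$. This step has $d_m$-length at most $t2^{-l}$, and it decreases $c$ by at least $t2^{-l-1}$.

Repeat the step. The largest point of the support strictly decreases, so after finitely many steps the support lies in $\{\beta\}\times\mathbb N$. The total $d_m$-length is at most $2\cdot2^{-m}$. Every original point has been replaced, so all second coordinates now exceed $m$. This proves $(*)$.

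Give $\prod_jW_j$ the product of the norm topologies, and let $S_{\beta,m}$ be the closure of $\{(\Phi_j(\sigma))_j:\sigma\in\Delta_{\beta,m}\}$. These closed sets decrease as $\beta$ increases. The product is separable and metrisable, so there is $\beta<\omega_1$ with $S_{\beta,m}=S_{\beta+1,m}$ for all $m$. Using this equality and $(*)$, choose successively $\sigma_m\in\Delta_{\beta+1,m}$ with
$$d_m(\sigma_m,\sigma_{m+1})\le2^{2-m}.$$
Apply $(*)$ again, with $0$ in place of $\beta$. This gives an escaping sequence $(\nu_m)$ in $\Delta$ with $d_m(\sigma_m,\nu_m)\le2^{1-m}$.

Since $d_m$ increases with $m$, each sequence $(\Phi_j(\nu_m))_m$ is Cauchy for every $p_l$. Pass to a subsequence along which they all converge weakly. By weak lower semicontinuity of $p_l$, they converge to their weak limits for every $p_l$. ∎

The two lemmas can be applied alternately, which suggests the following definition.

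**Definition 2.5.** *For $\alpha<\omega_1$, let $\mathcal P_\alpha$ consist of the continuous seminorms on $X$ which are asymptotically B-convex over some countable subset of $\bigcup_{\beta<\alpha}\mathcal P_\beta$. A seminorm is tame if it belongs to some $\mathcal P_\alpha$. The space $X$ is tame if its norm is tame.*

Thus membership of $\mathcal P_0$ is a condition on weakly null trees alone. The classes $\mathcal P_\alpha$ increase with $\alpha$. Each is closed under finite sums and positive multiples, and contains every seminorm dominated by one of its members. A seminorm which is asymptotically B-convex over countably many tame seminorms is itself tame.

If $T$ is a bounded operator and $p$ is tame, then $p\circ T$ is tame, by induction on $\alpha$. Indeed, a contraction $T$ maps $\{q\circ T:q\in\mathcal Q\}$-null trees to $\mathcal Q$-null trees. In particular, every space isomorphic to a subspace of a tame space is tame.

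**Proposition 2.6.** *Every countable family of tame seminorms has the Mazur property.*

**Proof.** We prove this for countable $\mathcal Q\subseteq\bigcup_{\beta<\alpha}\mathcal P_\beta$, by induction on $\alpha$. The empty family has been dealt with. Otherwise write $\mathcal Q=\{q_1,q_2,\dots\}$ and put $p_m=q_1+\dots+q_m$. Each $p_m$ belongs to some $\mathcal P_\beta$ with $\beta<\alpha$. By the inductive hypothesis and Lemma 2.3, it has the approximate Mazur property. Now apply Lemma 2.4. ∎

Our main result follows at once.

**Theorem 2.7.** *Every tame Banach space has the weak fixed point property, for every equivalent norm.*

**Proof.** Tameness is unaffected by renorming. Suppose that a tame space fails the wFPP. Take $K,F$ from Proposition 1.1, and $\Phi$ from Proposition 2.1 with $\epsilon=1/2$. By Proposition 2.6, $\Phi(\nu_n)$ converges in norm to some $y\in K$ along an escaping sequence. Hence some approximate fixed point sequence satisfies $\limsup_n\|z_n-y\|\le1/2$. This contradicts (1.2). ∎

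**Corollary 2.8.** *The following spaces are tame. Consequently every space isomorphic to a subspace of one of them has the wFPP.*

*(i) Spaces of non-trivial type, and spaces with the Schur property.*

*(ii) Separable spaces whose duals have the weak\* uniform Kadec–Klee property.*

*(iii) The $c_0$-sum and the $\ell_p$-sums, $1\le p<\infty$, of any sequence of tame spaces.*

**Proof.** (i) If $X$ has type $s>1$, then $b_N(\|\cdot\|,\emptyset)=O(N^{1/s})$. If $X$ has the Schur property, then $b_N(\|\cdot\|,\emptyset)=0$.

(ii) Let $\delta$ correspond to $\epsilon$ in the Kadec–Klee property. Let $x\in X$, and let $(x_k)$ be weakly null in the unit ball. Choose norming functionals $f_k$ for $x+x_k$. Pass to a subsequence which realises $\limsup_k\|x+x_k\|$ and along which $f_k\to f$ weak\*. If $\|f\|>1-\delta$, this upper limit is at most $\|x\|+\epsilon$. Otherwise it is at most $(1-\delta)\|x\|+1$. In both cases
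$$\limsup_k\|x+x_k\|\le\max(\|x\|,1/\delta)+\epsilon.$$
Iterating for each choice of signs gives $b_N(\|\cdot\|,\emptyset)\le1/\delta+N\epsilon$.

(iii) Let $\mathcal Q$ consist of the norms of the coordinates, which are tame seminorms on the sum. A sequence tending to $0$ in $\mathcal Q$ is asymptotically disjoint from each fixed vector. Hence $b_N(\|\cdot\|,\mathcal Q)$ is at most $1$ for the $c_0$-sum, and at most $N^{1/p}$ for the $\ell_p$-sum. If $p=1$, such a sequence tends to $0$ in norm, since otherwise a subsequence would be equivalent to the basis of $\ell_1$ and could not be weakly null. In that case $b_N(\|\cdot\|,\mathcal Q)=0$. ∎

By Pisier's theorem, a space without non-trivial type contains the spaces $\ell_1^n$ almost isometrically (see [Pi]). Hence *$L_1[0,1]$ is finitely representable in every Banach space which fails the wFPP*.

Every separable space of Szlenk index at most $\omega$ can be renormed so that (ii) applies [KOS]. Since the set in Proposition 1.1 is separable, *every Banach space of Szlenk index at most $\omega$ has the wFPP*. Part (iii) gives the wFPP for all renormings of spaces such as $c_0(L_p)$, $1<p<\infty$, and $\ell_1(c_0)$.

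We turn to symmetric operator spaces. Let $\mathcal M$ be a von Neumann algebra with a faithful normal semi-finite trace $\tau$, and let $\mu(x)$ denote the singular value function of a $\tau$-measurable operator $x$. Let $E$ be a symmetric Banach function space on $\mathbb R^+$ with order-continuous norm. Then $E(\mathcal M)=\{x:\mu(x)\in E\}$ is a Banach space under $\|x\|=\|\mu(x)\|_E$; see [DDDLS]. For $a\in\mathcal M$ and a projection $e\in\mathcal M$ we have [FK]
$$\mu(ax)\le\|a\|_\infty\,\mu(x),\qquad\mu(ex)\le\mu(x)\chi_{[0,\tau(e))}.$$

**Lemma 2.9.** *Let $(e_m)$ be projections of finite trace, and let $(u_n)\subseteq E(\mathcal M)$ satisfy $\lim_n\|e_mu_n\|_1=0$ for each $m$. After passing to a subsequence of $(u_n)$, there are projections $a_n$ such that $\|a_nu_n\|\to0$, and such that $\|x-a_nx\|\to0$ whenever $\|x-e_nx\|\to0$.*

**Proof.** Choose $\gamma_n>0$ with $\gamma_n\|e_n\|\to0$. Pass to a subsequence for which $\|e_nu_n\|_1\le\gamma_n/n$. Put
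$$h_n=|u_n^*e_n|,\qquad g_n=\chi_{(\gamma_n,\infty)}(h_n),\qquad a_n=e_n-g_n.$$
Then $g_n\le e_n$ and $\tau(g_n)\le1/n$. Since $a_nu_nu_n^*a_n=a_nh_n^2a_n\le\gamma_n^2a_n$, we have $\|a_nu_n\|\le\gamma_n\|e_n\|$. Finally,
$$\|x-a_nx\|\le\|x-e_nx\|+\|\mu(x)\chi_{[0,1/n)}\|_E,$$
and the last term tends to $0$ by order continuity. ∎

In the next proof, Proposition 2.6 supplies nearly fixed points which are asymptotically disjoint. The argument then concludes with an adaptation of Lin's projection argument [Li].

**Theorem 2.10.** *Let $E$ have order-continuous norm, and suppose that*
$$\kappa(t):=\sup\Big\{\int_0^t\mu_s(x)\,ds:\ x\in E(\mathcal M),\ \|x\|\le1\Big\}\longrightarrow0\quad\text{as }t\to0.\tag{2.4}$$
*Then $E(\mathcal M)$ has the wFPP.*

**Proof.** We first show that the continuous seminorm $x\mapsto\|ex\|_1$ belongs to $\mathcal P_0$ for every projection $e$ of finite trace. Let $\|x_j\|\le1$ and $t>0$. Truncating $|x_j|$ at height $\mu_t(x_j)$ in the polar decomposition gives
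$$x_j=x_j'+x_j'',\qquad\|x_j'\|_1\le\kappa(t),\qquad\|x_j''\|_\infty\le\kappa(t)/t.$$
Since $\|ey\|_1\le\tau(e)^{1/2}\|ey\|_2$, orthogonality of the signs yields
$$\mathbb E\Big\|e\sum_{j=1}^Nr_jx_j\Big\|_1\le N\kappa(t)+\sqrt N\,\tau(e)\,\kappa(t)/t.$$
The assertion follows from (2.4).

Suppose that the wFPP fails. Take $K,F$ from Proposition 1.1, and $\Phi$ from Proposition 2.1 with $\epsilon=1/16$. Let $(y_j)$ be dense in $K$, and put
$$e_m=\bigvee_{j\le m}\chi_{(1/m,\infty)}(|y_j^*|).$$
Order continuity implies that $\mu_t(y_j)\to0$ as $t\to\infty$, so $\tau(e_m)<\infty$. For $j\le m$ we have $\mu(y_j-e_my_j)\le\min(\mu(y_j),1/m)$. Hence $e_mx\to x$ for every $x$ in the linear span of $K$.

Apply Proposition 2.6 to $\Phi$ and the seminorms $\|e_m\,\cdot\,\|_1$. Translate $K$ so that the resulting weak limit is $0\in K$. We obtain points $u_n\in K$ and an approximate fixed point sequence $(z_n)$ with
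$$\limsup_n\|u_n-z_n\|\le\tfrac1{16},\qquad\lim_n\|e_mu_n\|_1=0\quad(m\in\mathbb N).$$
By (1.1), $\limsup_n\|R_mu_n-u_n\|\le1/8$ for each $m$. After passing to a subsequence, Lemma 2.9 gives projections $a_n$ with $a_nu_n\to0$ and $a_nx\to x$ for all $x\in K$.

Fix $m$, and put
$$x=R_m(0),\qquad w=R_m\big(\tfrac12(u_n+u_l)\big).$$
Write $o(1)$ for terms which tend to $0$ in norm when first $l\to\infty$ and then $n\to\infty$. The operator $2a_l-1$ is unitary, and
$$(2a_l-1)(u_n-u_l)=u_n+u_l+o(1).$$
Since $\|u_n-u_l\|\le1$, it follows that
$$\|w-x\|\le\tfrac12+o(1),\qquad\|w-u_n\|\le\tfrac58+o(1),\qquad\|w-u_l\|\le\tfrac58+o(1).$$
Consider the contractions
$$s_1=1-a_la_na_l,\qquad s_2=1-a_l(1-a_n)a_l,\qquad s_3=a_l.$$
Their sum is $2$, and each of $s_1x$, $s_2u_n$, $s_3u_l$ is $o(1)$. Therefore
$$2\|w\|\le\|s_1(w-x)\|+\|s_2(w-u_n)\|+\|s_3(w-u_l)\|+o(1)\le\tfrac74+o(1).$$
So each $R_m(K)$ contains a point of norm at most $9/10$. By (1.1) these points form an approximate fixed point sequence. This contradicts (1.2) with $a=0$. ∎

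**Corollary 2.11.** *For a symmetric Banach function space $E$ on $\mathbb R^+$ with order-continuous norm, the following are equivalent.*

*(i) Some integrable function supported in $[0,1]$ does not belong to $E$.*

*(ii) For every equivalent symmetric norm on $E$ and every $(\mathcal M,\tau)$, the space $E(\mathcal M)$ has the wFPP.*

**Proof.** Let $\varphi(t)=\|\chi_{[0,t)}\|_E$. The function $t/\varphi(t)$ is non-decreasing, and $\kappa(t)\le t/\varphi(t)$ ([KPS], II.4). If $t/\varphi(t)$ does not tend to $0$ with $t$, then $\varphi(t)\le Ct$ for some $C$. This gives $\|x\|_E\le C\|x\|_1$ for simple functions, and hence $L_1\subseteq E$. Thus (i) implies (2.4) for every equivalent symmetric norm, and (ii) follows.

If (i) fails, the closed graph theorem gives $\|x\|_E\le C\|x\|_1$ on $L_1[0,1]$. Then
$$\max\Big\{\int_0^1\mu_s(x)\,ds,\ C^{-1}\|x\|_E\Big\}$$
is an equivalent symmetric norm on $E$ which agrees with $\|\cdot\|_1$ on $L_1[0,1]$. It fails the wFPP by [Al]. ∎

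The corollary covers spaces which contain $c_0$, and so have neither a lower estimate nor the Radon–Nikodým property. Examples are the order-continuous parts of $L_{p,\infty}(\mathcal M)$, $1<p<\infty$, and of exponential Orlicz spaces.

If $\mathcal M=\mathcal L(H)$ with its usual trace, then $\int_0^t\mu_s(x)\,ds=t\|x\|_\infty$ for $t\le1$, so (2.4) is automatic. Hence *the unitary ideal $\mathcal C_E$ has the wFPP for every separable symmetric sequence space $E$*. For the ideal of compact operators this is due to Dowling and Randrianantoanina [DR].

## 3. Final remarks and related results

A Banach space is *strongly regular* if every non-empty closed bounded convex subset has convex combinations of slices of arbitrarily small diameter [GGMS]. Spaces with the Radon–Nikodým property or the point of continuity property are strongly regular.

The next theorem combines Theorem 2.7 with the results of [O] and [Ta]. No novelty is claimed for the idea of exchanging the terms of an average one at a time, which is used to prove (3.3); compare the finite switching argument of those papers.

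**Theorem 3.1.** *If $Y$ is strongly regular and $Z$ is tame, then every Banach space $X$ isomorphic to a subspace of $Y\oplus Z$ has the wFPP.*

**Proof.** There are a bounded operator $T:X\to Y$ and a tame seminorm $p$ on $X$ with $\|x\|\le\|Tx\|+p(x)$. Suppose that the wFPP fails. Take $K,F$ from Proposition 1.1, and $\Phi$ from Proposition 2.1 with $\epsilon=1/2$. Fix an approximate fixed point sequence $(v_n)$.

Consider the countably many formal expressions $H(a,z)$ built from two variables $a,z$ and constants in $\Phi(\Delta)$, by applying $F$ and forming rational convex combinations. Give weight $1$ to $a$, and weight $0$ to $z$ and to the constants. Extend the weight $w$ to all expressions by setting $w(FH)=w(H)$ and requiring it to respect convex combinations. By induction there are constants $C_H$ such that, for all $a,a',z\in K$,
$$\begin{aligned}\|H(a,z)-H(a',z)\|&\le w(H)\|a-a'\|,\\ \|H(a,z)-a\|&\le1-w(H)+C_H\|Fa-a\|.\end{aligned}\tag{3.1}$$
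When $w(H)>0$, define
$$\psi_H(a)=\text{weak-}\lim_{n,\,\mathcal U}H(a,v_n),\qquad\Psi_H(a)=\frac{\psi_H(a)-\text{weak-}\lim_{n,\,\mathcal U}H(v_n,v_n)}{w(H)}.$$
Each $\Psi_H$ is a nonexpansive map of $K$ into the unit ball, with relatively weakly compact range. Let $C$ be the closed convex hull of the union of these ranges.

By Proposition 2.6 there is an escaping sequence such that $y_n=\Phi(\nu_n)$ converges weakly to some $y\in K$, and each $\Psi_H(y_n)$ converges weakly and in $p$ to some $c_H\in C$. Let $(z_n)$ be an approximate fixed point sequence with $\limsup_n\|y_n-z_n\|\le1/2$.

We first show that, for finitely many $H_i$ and convex coefficients $t_i$,
$$\liminf_n\|\zeta_n\|\ge\tfrac12,\qquad\text{where }\ \zeta_n=\sum_it_i\big(\Psi_{H_i}(y_n)-c_{H_i}\big).\tag{3.2}$$
Choose $\gamma>0$ so that the numbers $\theta_i=\gamma t_i/w(H_i)$ have sum $1$, and put $\psi=\sum_i\theta_i\psi_{H_i}$. By (3.1), $\psi$ is $\gamma$-Lipschitz and $\|\psi(z_n)-z_n\|\le1-\gamma+o(1)$. Let $b\in K$ be the weak limit of $\psi(y_n)$. Then (1.2) gives
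$$\gamma\|\zeta_n\|=\|\psi(y_n)-b\|\ge\|z_n-b\|-\|\psi(z_n)-z_n\|-\gamma\|y_n-z_n\|\ge\gamma/2-o(1).$$
This proves (3.2).

Next we show that, for every $f\in X^*$ of norm one,
$$\sup_Cf=s:=\sup_Hf(c_H).\tag{3.3}$$
Fix $H$ of positive weight, $a_0\in K$ and $\eta>0$. Let $S$ range over the expressions which involve only the variable $a$ and no constants. The closure of the set of points $S(y)$ is convex and $F$-invariant, so it equals $K$. Choose such an $S$ with $\|S(y)-a_0\|<\eta$.

For a finitely supported rational vector $\sigma\ge0$ of total mass $|\sigma|\le1$, put
$$g(\sigma)=\frac1{w(H)}\lim_{n,\,\mathcal U}f\Big(H\Big(S\Big(\sum_i\sigma_iy_i+(1-|\sigma|)v_n\Big),v_n\Big)-H(v_n,v_n)\Big).$$
The function $g$ is $1$-Lipschitz for the $\ell_1$ metric. Since $w(S)=1$, (3.1) gives $g(0)=0$. For rational $0<t\le1-|\sigma|$, the expression
$$H'(a,z)=H\Big(S\Big(\sum_i\sigma_iy_i+ta+(1-|\sigma|-t)z\Big),z\Big)$$
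has weight $tw(H)$. Hence
$$g(\sigma+t\mathbf 1_k)-g(\sigma)=t\,f(\Psi_{H'}(y_k))\longrightarrow t\,f(c_{H'})\le ts\qquad(k\to\infty).$$
The pairs $(\sigma,t)$ with $\sigma$ supported in a given finite set form a totally bounded set. Since $g$ is Lipschitz, we can choose $k_1<k_2<\cdots$ such that
$$g(\sigma+t\mathbf 1_{k_j})\le g(\sigma)+ts+2^{-j}\eta$$
for all such pairs with $\sigma$ supported in $\{k_1,\dots,k_{j-1}\}$.

By Mazur's theorem there is $\sigma\in\Delta$, supported in $\{k_1,k_2,\dots\}$, with $\|\sum_i\sigma_iy_i-y\|<\eta$. Adding its coordinates in order, we find
$$f\Big(\Psi_H\Big(S\Big(\sum_i\sigma_iy_i\Big)\Big)\Big)=g(\sigma)\le s+\eta.$$
Thus $f(\Psi_H(a_0))\le s+3\eta$, and (3.3) follows.

Finally, choose open slices of $\overline{T(C)}$ and convex coefficients $t_i$ whose combination has diameter less than $1/4$. By (3.3), the $i$-th slice contains some $Tc_{H_i}$. It therefore contains $T\Psi_{H_i}(y_n)$ for all large $n$. So $\|T\zeta_n\|<1/4$ for large $n$, while $p(\zeta_n)\to0$. This contradicts (3.2). ∎

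Trees cannot be replaced by sequences in Theorem 2.7. Indeed, by Szlenk's theorem [Sz], every weakly null sequence in $L_1[0,1]$ has a subsequence whose $N$-term sums are $o(N)$.

Our results do not decide whether every Asplund space has the wFPP. By Proposition 2.1, it would suffice to show that every admissible map into such a space converges in norm along some escaping sequence. The question in [Ba], whether every space with an unconditional basis has the wFPP, is also left open.
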